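# The Bogomolov property for modular Galois representations without image hypotheses

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the field cut out by the adelic Galois representation of a newform has the Bogomolov property as soon as $a_p=0$ at one prime not dividing the level, or the form is supercuspidal at one prime. There is no condition on the size of $p$, the residual image, the nebentypus or the coefficient field. We also prove that every $\lambda$-adic representation of every newform has the Bogomolov property, which is the first part of a conjecture of Amoroso and Terracini. Finally, we prove David's conjecture for abelian varieties with one place of potentially supersingular reduction.

## 1. Introduction

Let $h$ be the absolute logarithmic Weil height. A field $L\subset\overline{\mathbb Q}$ has *property (B)* if $h$ is bounded below by a positive constant on the elements of $L^\times$ that are not roots of unity. For a representation $\rho$ of $G_K$, let $K(\rho)$ be the fixed field of its kernel.

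Let $f=\sum a_nq^n$ be a newform of weight $k\ge2$, level $N$, nebentypus $\chi$ and coefficient field $E$. Write $\rho_{f,\lambda}:G_{\mathbb Q}\to \mathrm{GL}_2(E_\lambda)$ for its $\lambda$-adic representations, and put
$$\rho_{f,\ell}=\bigoplus_{\lambda\mid\ell}\rho_{f,\lambda},\qquad \widehat\rho_f=\prod_\ell\rho_{f,\ell}.$$
Amoroso and Terracini conjectured the following ([AT]; see [Ter, Conjecture 3.1]).

* **(a)** $\mathbb Q(\rho_{f,\lambda})$ has (B) for every $f$ and $\lambda$.
* **(b)** $\mathbb Q(\widehat\rho_f)$ has (B) for every $f$.

A related conjecture of David predicts (B) for $K(A_{\rm tors})$, for every abelian variety $A$ over a number field $K$.

### Previous results

The CM cases follow from property (B) for $K^{\rm ab}$, due to Amoroso and Zannier [AZ]. Habegger [Hab] treated all elliptic curves over $\mathbb Q$. Plessis [Ple] and Sahu [Sah] treated elliptic curves over number fields having a supersingular place that satisfies further conditions.

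Amoroso and Terracini [AT] (for trivial $\chi$) and Piras [Pir] (for nontrivial $\chi$) proved (b) in the presence of a suitable prime $p$. Piras's hypotheses are:

* (P0) $p\nmid N$;
* (P1) $a_p=0$;
* (P2) on the subgroup of $G_{\mathbb Q}$ determined by the inner twists, the image modulo $p$ contains $\mathrm{SL}_2(\mathcal O/p\mathcal O)$, where $\mathcal O$ is the ring of integers of the subfield of $E$ fixed by the inner twists;
* (P3) $p\ge5$, $p\nmid k-1$ and $\frac{p+1}2\nmid k-1$.

Conti, Piras and Terracini [CPT, Theorem A] then proved (b) for forms on $\Gamma_0(N)$ with $E=\mathbb Q$ that are supercuspidal at an odd prime $p$. When the local $p$-adic representation is induced, they also require $p\geq5$ and residual image containing $\mathrm{SL}_2(\mathbb F_p)$.

Conti and Terracini [CT] proved (B) for $p$-adic representations with large local image. The survey [Ter] lists both (a) and (b) as conjectures.

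### New results

Call a prime $p$ *admissible* for $f$ if the local component $\pi_{f,p}$ is either supercuspidal, or a principal series $\pi(\eta_1,\eta_2)$ with $\eta_1/\eta_2$ nontrivial and of finite order. For $p\nmid N$, this means that the ratio of the roots of $X^2-a_pX+\chi(p)p^{k-1}$ is a root of unity other than $1$. The ratio is $-1$ exactly when $a_p=0$.

Following [Pir], call a Galois extension $F/K$ *ADZ* at a finite place if an open subgroup of a decomposition group at that place is central in $\mathrm{Gal}(F/K)$. Extensions with bounded local degrees at that place are examples.

**Theorem A.** *Let $f_1,\dots,f_r$ be newforms of weights $\ge2$ with a common admissible prime $p$. Let $K$ be any number field, and let $F/K$ be ADZ at a place above $p$ (for example $F=K$). Then*
$$F\cdot K^{\rm ab}\cdot\mathbb Q(\widehat\rho_{f_1})\cdots\mathbb Q(\widehat\rho_{f_r})$$
*has (B). In particular, conjecture (b) holds for $f$ if some prime $p\ge 2$ satisfies one of the following:*

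1. *$p\nmid N$ and $a_p=0$;*
2. *$\pi_{f,p}$ is supercuspidal;*
3. *$\operatorname{ord}_pN$ is odd, at least $3$, and larger than $2\operatorname{ord}_p(\operatorname{cond}\chi)$.*

Case 1 removes (P2) and (P3) from the theorem of [Pir]. Case 2 removes all the auxiliary hypotheses of [CPT, Theorem A]. Case 3 covers, for instance, every newform of every weight $k\geq2$ on $\Gamma_0(8M)$ with $M$ odd.

**Theorem B.** *Let $f_1,\dots,f_r$ be arbitrary newforms of weights $\ge2$, let $S$ be a finite set of primes, and let $K$ be a number field. Then the compositum of $K^{\rm ab}$ and the fields $\mathbb Q(\rho_{f_i,\ell})$, for $1\le i\le r$ and $\ell\in S$, has (B). In particular, conjecture (a) is true.*

**Theorem C.** *Let $A$ be an abelian variety over a number field $K$, with potentially good reduction at a finite place. Suppose that a positive power of the Frobenius endomorphism of the reduction lifts to $\operatorname{End}(A_{\overline K})\otimes\mathbb Q$. This holds, for example, if the reduction is supersingular. Then $K^{\rm ab}(A_{\rm tors})$ has (B).*

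We do not prove (b) for forms with no admissible prime, and we do not make the constants explicit.

All three results rest on the following descent theorem.

**Theorem D.** *Let $K$ be a number field and $L/K$ a Galois extension with group $G$, such that $\mu_{p^\infty}\subset L$. Let $P\subset G$ be the wild inertia group at a place $w\mid p$. Let $\mathcal N$ be a closed normal subgroup of $G$ that is a $p$-adic Lie group and contains an open subgroup of $P$.*

*Then there are a constant $c>0$ and a closed subgroup $U\subset\mathcal N$, normal in $G$ and containing an open subgroup of $P$, with the following properties.*

1. *If $\alpha\in L^\times$ and $h(\alpha)<c$, then $u\alpha/\alpha\in\mu_{p^\infty}$ for all $u\in U$.*
2. *If $\operatorname{Lie}\mathcal N$ is reductive, there is an integer $m\ge 0$ such that $\alpha^{p^m}\in\mu_{p^\infty}\cdot L^U$ for all such $\alpha$.*

### The method

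Earlier proofs descend along a given filtration of the Galois group. They need a "normal closure lemma", saying that each graded piece is generated by conjugates of ramification groups. This is where the image hypotheses enter.

We instead construct the filtration from the conjugates of wild inertia, so that the normal closure property holds by construction (Lemma 2). The descent takes place in $L^\times/\mu_{p^\infty}$, using a Kummer-theoretic lemma (Lemma 4). It stops at a field $L^U$, usually of infinite degree, which in our applications turns out to be ADZ.

Several ideas are borrowed. Lemma 1 combines the congruence method of [AD], the acceleration lemma of [ADZ] and the centralizer argument of [Hab, AT]. The use of Sen's theorem comes from [CT, CPT]; Lemma 3 extends their estimate to allow infinite tame ramification. Central elements are used to remove roots of unity in [Hab, AT]. The relevance of supercuspidal primes was observed in [CPT].

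## 2. Results used

For a place $w\mid p$ we normalize $|p|_w=1/p$. Besides local class field theory and the standard theory of ramification groups [Ser, Ch. IV], we use the following.

**(ADZ)** [ADZ, Theorem 1.5]. A Galois extension of a number field that is ADZ at some finite place has (B).

**(Uniform groups)** [DDMS, Chs. 1, 4, 8, 9]. A compact $p$-adic Lie group has an open characteristic uniform subgroup. The maps $\log$ and $\exp$ identify uniform groups, functorially, with powerful Lie lattices over $\mathbb Z_p$. A lattice $\Lambda$ with $[\Lambda,\Lambda]\subset p^2\Lambda$ is powerful. If $U_0=\exp\Lambda$ is uniform, then $U_n=\exp(p^n\Lambda)$ is the set of $p^n$-th powers in $U_0$, and
$$U_n/U_{n+1}\cong p^n\Lambda/p^{n+1}\Lambda,\qquad [U_m,U_n]\subset U_{m+n+1}.$$

**(Sen)** [Sen]; for this formulation see also [CPT, §2]. Let $\Omega$ be a complete discretely valued field of characteristic $0$, with perfect residue field of characteristic $p$ and absolute ramification index $e$. Suppose that a totally ramified Galois extension of $\Omega$ has a uniform group $H_0$ of positive dimension. Let $H_n$ be the group of $p^n$-th powers in $H_0$. Then there is $b>0$ such that the upper ramification groups satisfy
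$$(H_0)^{ne+b}\subset H_n\subset (H_0)^{ne-b}\qquad(n\ge0).$$
Here a negative upper index denotes the whole group.

We also use that a semisimple $p$-adic representation of a compact group stays semisimple on open subgroups. Hence the Lie algebra of its image has a faithful semisimple module, and so is reductive.

## 3. Proof of Theorem D

### 3.1. A height inequality

**Lemma 1.** *Let $M/K$ be a Galois extension of a number field, let $w\mid p$ be a place of $M$, and let $0<\xi\le1$. Suppose that $\sigma\in\mathrm{Gal}(M/K)$ has at most $C$ conjugates, and that*
$$|\sigma x-x|_w\le p^{-\xi}\quad\text{for all }x\in M\text{ with }|x|_w\le1.\tag{1}$$
*Then there is $c_0>0$, depending only on $p,\xi,C$ and $[K:\mathbb Q]$, such that $\sigma\beta/\beta\in\mu_{p^\infty}$ for all $\beta\in M^\times$ with $h(\beta)<c_0$.*

*Proof.* Let $K_1$ be the fixed field of the centralizer of $\sigma$. Its degree over $\mathbb Q$ is at most $d=C[K:\mathbb Q]$. The centralizer acts transitively on the places of $M$ above $w|_{K_1}$. Hence (1) holds at every such place $w'$.

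Suppose that $x,y$ are $w'$-integral and $|x-y|_{w'}\le p^{-\xi}$. The binomial theorem gives
$$|x^p-y^p|_{w'}\le|x-y|_{w'}\max\bigl(|x-y|_{w'}^{p-1},p^{-1}\bigr)\le p^{-\xi}|x-y|_{w'}.$$
Fix an integer $t\ge 2d/\xi$ and put $\gamma=\beta^{p^t}$. Apply (1) to whichever of $\beta,\beta^{-1}$ is $w'$-integral, and iterate the last inequality. This gives
$$|\sigma\gamma-\gamma|_{w'}\le p^{-2d}\max(1,|\sigma\gamma|_{w'})\max(1,|\gamma|_{w'}).$$
At the other finite places the same bound holds with $1$ in place of $p^{-2d}$. At the infinite places it holds with $2$.

In the normalized product formula for $K_1(\beta,\sigma\beta)$, the places above $w|_{K_1}$ have total weight at least $1/d$. So if $\sigma\gamma\ne\gamma$, then
$$0\le \log2-2\log p+2p^th(\beta).$$
We may therefore take $c_0=(\log 2)/(2p^t)$. ∎

### 3.2. A filtration adapted to inertia

For the rest of §3 we use the notation of Theorem D. Let $\varepsilon:G\to\mathbb Z_p^\times$ be the cyclotomic character. Put
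$$H=P\cap\mathcal N,\qquad\mathfrak h=\operatorname{Lie}H,\qquad \mathfrak u=\sum_{g\in G}\operatorname{Ad}(g)\mathfrak h .$$
The subspace $\mathfrak u$ is stable under $\operatorname{Ad}(\mathcal N)$, so it is an ideal of $\operatorname{Lie}\mathcal N$. Since $H$ is open in $P$, the group $\varepsilon(H)$ is infinite. In particular $\mathfrak h\neq0$.

**Lemma 2.** *There is a uniform subgroup $U_0\subset\mathcal N$, normal in $G$, with Lie algebra $\mathfrak u$ and with $\varepsilon(U_0)\subset1+p^2\mathbb Z_p$, that has the following properties. Let $U_n$ be the group of $p^n$-th powers in $U_0$, and put $H_n=H\cap U_n$.*

1. *$H_0$ is uniform and open in $P$, and $H_n$ is its group of $p^n$-th powers.*
2. *For every $n\ge 0$, the group $U_n/U_{n+1}$ is generated by the $G$-conjugates of the image of $H_n$.*

*Proof.* Choose an open characteristic uniform subgroup $\exp\Lambda'$ of $\mathcal N$. The lattice $\Lambda'$ is $G$-stable. After multiplying it by a power of $p$, we may assume that
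$$H\cap\exp\Lambda'=\exp(\mathfrak h\cap\Lambda').$$
Define
$$\Lambda''=\sum_{g\in G}\operatorname{Ad}(g)(\mathfrak h\cap\Lambda')\subset\Lambda'.$$
This is a $G$-stable lattice in $\mathfrak u$, and $\mathfrak h\cap\Lambda''=\mathfrak h\cap\Lambda'$.

Put $\Lambda=p^j\Lambda''$, with $j$ so large that $[\Lambda,\Lambda]\subset p^2\Lambda$ and $\varepsilon(\exp\Lambda)\subset1+p^2\mathbb Z_p$. Then $\Lambda$ and $\mathfrak h\cap\Lambda$ are powerful. With $U_0=\exp\Lambda$ we have $H_n=\exp\bigl(p^n(\mathfrak h\cap\Lambda)\bigr)$, which proves the first assertion.

By construction, the conjugates of $\mathfrak h\cap\Lambda$ generate $\Lambda$. The second assertion follows from the $G$-equivariant isomorphism $U_n/U_{n+1}\cong p^n\Lambda/p^{n+1}\Lambda$. ∎

### 3.3. A uniform congruence

**Lemma 3.** *There are an integer $a\ge1$ and a number $0<\xi\le1$ such that*
$$|\sigma x-x|_w\le p^{-\xi}$$
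*for all $n\ge a$, all $\sigma\in H_n$, and all $x\in L^{U_{n+1}}$ with $|x|_w\le1$.*

*Proof.* By the Schur–Zassenhaus theorem, the inertia group at $w$ is $I=P\rtimes T$, with $T$ procyclic of order prime to $p$. The group $\mathrm{GL}(\Lambda)$ has an open pro-$p$ subgroup, so an open subgroup $T_0$ of $T$ centralizes $U_0$. Thus $J=H_0\times T_0$ is an open subgroup of $I$.

Let $\Omega$ be the completion of $L^J$ at $w$. It is discretely valued with perfect residue field, and $L\Omega/\Omega$ is totally ramified with group $J$. Let $e$ be the absolute ramification index of $\Omega$.

For $s>0$, the upper ramification group $J^s$ lies in $H_0$ and maps isomorphically onto $(J/T_0)^s$. Applying (Sen) to $J/T_0\cong H_0$ gives $b>0$ with
$$J^{ne+b}\subset H_n\quad(n\ge0),\qquad H_n\subset J^{ne-b}\quad(ne>b).$$
Choose an integer $a$ with $ae\ge2b+e$, and put $\xi=p^{-(a+1)\dim\mathfrak h}$.

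Let $n,\sigma,x$ be as in the statement. Then $x$ is fixed by $H_{n+1}\times T'$ for some open subgroup $T'\subset T_0$. So $x$ lies in the extension of $\Omega$ with finite Galois group $\Gamma=J/(H_{n+1}\times T')$. Let $\nu$ be the normalized valuation of this extension, so that $\nu(p)=e|\Gamma|$.

The image of $\sigma$ lies in $\Gamma^{ne-b}=\Gamma_{\psi(ne-b)}$, where $\psi(t)=\int_0^t[\Gamma:\Gamma^s]\,ds$ is Herbrand's function. Therefore
$$\frac{\nu(\sigma x-x)}{\nu(p)}\ \ge\ \frac{\psi(ne-b)}{e|\Gamma|}\ =\ \frac1e\int_0^{ne-b}\frac{ds}{|\Gamma^s|}.$$
The interval $(n-a)e+b\le s\le ne-b$ has length at least $e$. On it we have $|\Gamma^s|\le[H_{n-a}:H_{n+1}]=1/\xi$. So the right-hand side is at least $\xi$. ∎

### 3.4. Removing radicals

Let $X=L^\times/\mu_{p^\infty}$, regarded as an additive $G$-module. It has no $p$-torsion. Write $[\alpha]$ for the class of $\alpha$.

A class fixed by $U_{n+1}$ need not have a representative fixed by $U_{n+1}$. The next lemma corrects this at a cost in height that does not depend on $n$.

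**Lemma 4.** *Let $n\ge1$ and $\sigma\in U_n$. If $U_{n+1}$ fixes $[\alpha]$, then*
$$(\sigma\alpha/\alpha)^p\in\mu_{p^\infty}\cdot L^{U_{n+1}}.$$

*Proof.* Let $W=U_{n+1}\cap\ker\varepsilon$, which is normal in $G$. Let $Y=W/\overline{[W,W]}$. This is a finitely generated $\mathbb Z_p$-module, which we write additively.

If $U_{n+1}$ fixes $[x]$, then $u\mapsto ux/x$ defines a continuous homomorphism $\kappa_x:Y\to\mu_{p^\infty}$. It depends only on $[x]$ and is multiplicative in $x$. From the identity $u\sigma x/\sigma x=\sigma\bigl(\kappa_x(\sigma^{-1}u\sigma)\bigr)$ we get
$$\kappa_{\sigma x}=\kappa_x\circ\theta,\qquad\text{where }\ \theta(u)=\varepsilon(\sigma)\cdot(\sigma^{-1}u\sigma)\ \text{ in }Y.$$

Put $R=\theta-1$. We claim that $RY\subset p^2Y$. For $u\in W$, the commutator $\sigma^{-1}u\sigma u^{-1}$ lies in $U_{2n+2}\subset U_{n+3}$. It therefore equals $y^{p^2}$ for some $y\in U_{n+1}$. We have $\varepsilon(y)^{p^2}=1$, and $1+p^2\mathbb Z_p$ is torsion-free, so $y\in W$. Since also $\varepsilon(\sigma)\equiv1\pmod{p^2}$, the claim follows.

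Let $B=pRY$. For $j\ge2$ the claim gives $R^jY\subset p^2RY=pB$. The expansion
$$\theta^p-1=pR+\sum_{j=2}^p\binom pjR^j$$
then shows that $(\theta^p-1)Y+pB=B$. By Nakayama's lemma, $(\theta^p-1)Y=B$.

Since $\sigma^p\in U_{n+1}$ fixes $[\alpha]$, we have $\kappa_\alpha\circ\theta^p=\kappa_\alpha$. Hence $\kappa_\alpha$ is trivial on $B$. For $\beta=(\sigma\alpha/\alpha)^p$, this says that $\kappa_\beta=\kappa_\alpha\circ pR$ is trivial. So $W$ fixes $\beta$.

Finally, $\varepsilon$ identifies $U_{n+1}/W$ with a nontrivial closed subgroup of $1+p^2\mathbb Z_p$. Let $\gamma\in U_{n+1}$ lift a topological generator. Since $U_{n+1}$ is normal, it fixes $[\sigma\alpha]$ and hence $[\beta]$. Thus $\gamma\beta/\beta\in\mu_{p^\infty}$.

As $\varepsilon(\gamma)\ne1$ and $\mu_{p^\infty}$ is divisible, there is $\zeta\in\mu_{p^\infty}$ with
$$\gamma\beta/\beta=\zeta^{\varepsilon(\gamma)-1}=\gamma\zeta/\zeta.$$
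Then $\beta/\zeta$ is fixed by $W$ and by $\gamma$, hence by $U_{n+1}$. ∎

### 3.5. The descent

Take $a$ and $\xi$ from Lemma 3. Take $c_0$ from Lemma 1 with $C=p^{\dim\mathfrak u}$. Put
$$U=U_a,\qquad c=c_0/(2p).$$
Then $U$ is normal in $G$ and contains the open subgroup $H_a$ of $P$.

*Proof of Theorem D(1).* Let $h(\alpha)<c$. The group $U_n$ fixes $\alpha$ for large $n$. By descending induction, it suffices to prove that if $n\ge a$ and $U_{n+1}$ fixes $[\alpha]$, then $U_n$ fixes $[\alpha]$.

Let $\sigma\in H_n$, and let $\alpha'$ be any $G$-conjugate of $\alpha$. By normality, $U_{n+1}$ fixes $[\alpha']$. Lemma 4 gives an element $\beta$ of $M=L^{U_{n+1}}$ with
$$[\beta]=p(\sigma-1)[\alpha'],\qquad h(\beta)\le2p\,h(\alpha)<c_0.$$

The restriction $\sigma|_M$ lies in the normal subgroup $U_n/U_{n+1}$ of $\mathrm{Gal}(M/K)$, which has order $C$. So it has at most $C$ conjugates. By Lemmas 3 and 1, $\sigma$ fixes $[\beta]$. Since $X$ has no $p$-torsion, we obtain
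$$(\sigma-1)^2[\alpha']=0.$$
As $\sigma^p\in U_{n+1}$, it follows that
$$0=(\sigma^p-1)[\alpha']=p(\sigma-1)[\alpha'].$$
Hence $\sigma$ fixes $[\alpha']$.

This holds for every conjugate $\alpha'$, so every $G$-conjugate of $H_n$ fixes $[\alpha]$. By Lemma 2(2), $U_n$ fixes $[\alpha]$. The element $\alpha$ is the same at every step of the induction, so no loss in height accumulates. ∎

*Proof of Theorem D(2).* An ideal of a reductive Lie algebra is reductive. So $\mathfrak u$ is the sum of its center and $[\mathfrak u,\mathfrak u]$. The differential of $\varepsilon$ is nonzero on $\mathfrak u$, and hence on its center. Therefore there is a central element $z$ of $U$ with $\varepsilon(z)\ne1$. Write $\varepsilon(z)-1=p^mt$ with $t\in\mathbb Z_p^\times$.

Let $h(\alpha)<c$. By part 1, $\kappa(u)=u\alpha/\alpha$ lies in $\mu_{p^\infty}$ for all $u\in U$. The equality $zu\alpha=uz\alpha$ gives
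$$\kappa(u)^{\varepsilon(z)-1}=u(\kappa(z))/\kappa(z).$$
Choose $\zeta\in\mu_{p^\infty}$ with $\zeta^t=\kappa(z)$. Then $\kappa(u)^{p^m}=u\zeta/\zeta$ for all $u\in U$. Hence $\alpha^{p^m}/\zeta\in L^U$. ∎

## 4. A criterion for Galois representations

Let $K$ be a number field, $S$ a finite set of primes, and $p\in S$. For each $\ell\in S$, fix:

* a place $w_\ell\mid\ell$ of $\overline{\mathbb Q}$, with decomposition, inertia and wild inertia groups $D_\ell\supset I_\ell\supset P_\ell$ in $G_K$;
* a continuous semisimple representation $\rho_\ell$ of $G_K$ on a finite-dimensional $\mathbb Q_\ell$-vector space.

Let $\mathfrak g_\ell=\operatorname{Lie}\rho_\ell(G_K)$, and let $\mathfrak z_\ell$ be its center. Let $\mathfrak j_\ell$ be the ideal of $\mathfrak g_\ell$ generated by $\operatorname{Lie}\rho_\ell(I_\ell)$.

**Theorem E.** *Let $F/K$ be a Galois extension. Assume that:*

* *(i) $\operatorname{Lie}\rho_\ell(D_p)\subset\mathfrak z_\ell+\mathfrak j_\ell$ for every $\ell\in S$;*
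* *(ii) $F/K$ is ADZ at $w_p$, and $P_\ell$ has finite image in $\mathrm{Gal}(F/K)$ for every $\ell\in S\setminus\{p\}$.*

*Then for every finite extension $K'/K$, the compositum $L$ of $F$, $K'^{\,\rm ab}$ and the fields $K(\rho_\ell)$, $\ell\in S$, has (B).*

*Proof.* The hypotheses are preserved under finite extension of the base field, and enlarging $K'$ enlarges $L$. So we may assume that $K'=K$ and that each group $G_\ell=\rho_\ell(G_K)$ is uniform.

The center $C_\ell$ of $G_\ell$ then has Lie algebra $\mathfrak z_\ell$. Since $G_\ell$ is pro-$\ell$, we also have $\rho_\ell(I_\ell)=\rho_\ell(P_\ell)$, and $\rho_\ell(P_{\ell'})=1$ for $\ell'\ne\ell$. Put $Q=\mathrm{Gal}(FK^{\rm ab}/K)$, so that
$$G=\mathrm{Gal}(L/K)\subset Q\times\prod_{\ell\in S}G_\ell .$$

*Step 1: the normal Lie subgroups.* By (ii), some open subgroup $D'\subset D_p$ has central image in $Q$. Put $P'_p=P_p\cap D'$. For $\ell\ne p$, let $P'_\ell$ be an open subgroup of $P_\ell$ that acts trivially on $F$.

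In both cases the image $Z_\ell$ of $P'_\ell$ in $Q$ is central. It embeds in the wild inertia group of an abelian extension of a finite extension of $\mathbb Q_\ell$. By local class field theory, it is a finitely generated $\mathbb Z_\ell$-module.

Put $\mathcal N_\ell=G\cap(Z_\ell\times G_\ell)$, the other coordinates being $1$. This is a closed normal subgroup of $G$. It is an $\ell$-adic Lie group, and it contains the image of $P'_\ell$.

We check that its Lie algebra is reductive. The projection $\mathfrak n'$ of $\operatorname{Lie}\mathcal N_\ell$ to $\mathfrak g_\ell$ is an ideal, hence reductive. Thus $\operatorname{Lie}\mathcal N_\ell$ is a subalgebra of the reductive algebra $\operatorname{Lie}Z_\ell\oplus\mathfrak n'$. It surjects onto $\mathfrak n'$, so it contains the derived algebra $0\oplus[\mathfrak n',\mathfrak n']$. It is therefore an ideal of a reductive algebra, and so is reductive.

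*Step 2: descent.* The field $L$ contains all roots of unity. Apply Theorem D at each $\ell\in S$, obtaining a group $U^{(\ell)}\subset\mathcal N_\ell$ and constants $c_\ell,m_\ell$. Put
$$U=\prod_{\ell\in S} U^{(\ell)},\qquad m=\prod_{\ell\in S}\ell^{m_\ell}.$$
Since $Z_\ell$ lies in an inertia group above $\ell$, the group $U^{(\ell)}$ fixes all roots of unity of order prime to $\ell$.

Let $\alpha\in L^\times$ satisfy $m\,h(\alpha)<\min_\ell c_\ell$. Apply Theorem D(2) successively at the primes of $S$. The step at $\ell$ raises the current element to the power $\ell^{m_\ell}$ and multiplies it by an element of $\mu_{\ell^\infty}$. It produces invariance under $U^{(\ell)}$ and preserves the invariance already obtained.

We end with $\zeta\alpha^m\in L^U$ for some root of unity $\zeta$. So it suffices to prove that $L^U$ has (B).

*Step 3: the remaining field is ADZ.* The group $\rho_\ell(U^{(\ell)})$ is normal in $G_\ell$ and contains an open subgroup of $\rho_\ell(I_\ell)$. Hence its Lie algebra contains $\mathfrak j_\ell$. By (i), after shrinking $D'$ we have
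$$\rho_\ell(D')\subset C_\ell\cdot\rho_\ell(U^{(\ell)})\qquad\text{for all }\ell\in S.$$

Let $\delta$ lie in the image of $D'$ in $G$. Choose $u_\ell\in U^{(\ell)}$ with $\rho_\ell(\delta u_\ell^{-1})\in C_\ell$. Then $\delta\prod_\ell u_\ell^{-1}$ has central image in $Q$ and in every $G_\ell$, so it is central in $G$.

Thus $D'$ has central image in $G/U$. This says that $L^U/K$ is ADZ at $w_p$, and (ADZ) completes the proof. ∎

## 5. Modular forms

We use three standard facts about a newform $f$ of weight $k\ge2$.

* **(M1)** Each $\rho_{f,\lambda}$ is irreducible over $E_\lambda$ [Rib]. Hence it is semisimple over $\mathbb Q_\ell$, where $\lambda\mid\ell$.
* **(M2)** For $\lambda\mid\ell$, the representation $\rho_{f,\lambda}$ is Hodge–Tate at $\ell$, with two weights differing by $k-1$. Each of the two summands of its Hodge–Tate decomposition is free of rank one over $E_\lambda\otimes_{\mathbb Q_\ell}\mathbb C_\ell$ [Fa2].
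* **(M3)** For $\lambda\nmid p$, the Frobenius-semisimplified Weil–Deligne representation of $\rho_{f,\lambda}$ at $p$ is the Langlands parameter of $\pi_{f,p}$ [Car]. This holds up to the dual and twist fixed by the normalization. Coefficients are identified by an isomorphism $\mathbb C\cong\overline{E_\lambda}$ over $E$.

**Lemma 5.** *Let $f_1,\dots,f_r$ be newforms of weights $\ge2$, let $\ell$ be any prime, and let $\rho_\ell=\bigoplus_i\rho_{f_i,\ell}|_{G_K}$. Then $\mathfrak g_\ell=\mathfrak z_\ell+\mathfrak j_\ell$, for any choice of $w_\ell$.*

*Proof.* By (M1), $\mathfrak g_\ell$ is reductive. So $\mathfrak g_\ell=\mathfrak j_\ell\oplus\mathfrak c$ for an ideal $\mathfrak c$ commuting with $\mathfrak j_\ell$.

Consider one summand $\rho_{f_i,\lambda}$, and write $E$ for the coefficient field of $f_i$. Its Hodge–Tate decomposition is preserved by every endomorphism that commutes with an open subgroup of $I_\ell$. If such a subgroup acted by $E_\lambda$-scalars, the decomposition would be preserved by all of $M_2(E_\lambda)$. This contradicts (M2).

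Hence the image of $\mathfrak j_\ell$ in $M_2(E_\lambda)$ contains a nonscalar matrix. The centralizer of a nonscalar $2\times2$ matrix is commutative, so $\mathfrak c$ has abelian image in $M_2(E_\lambda)$.

This holds for every summand, so $\mathfrak c$ is abelian. Since it commutes with $\mathfrak j_\ell$, it lies in $\mathfrak z_\ell$. ∎

*Proof of Theorem B.* We may assume that $S$ is nonempty. Apply Theorem E with $F=K$, any $p\in S$, and $\rho_\ell=\bigoplus_i\rho_{f_i,\ell}|_{G_K}$. Condition (i) holds by Lemma 5, and (ii) is trivial. ∎

**Lemma 6.** *If $p$ is admissible for $f$, then a single open subgroup of $G_{\mathbb Q_p}$ acts by scalars in every $\rho_{f,\lambda}$ with $\lambda\nmid p$.*

*Proof.* The parameter of $\pi_{f,p}$ has zero monodromy. Its Weil group representation $\tau$ is either irreducible, or a sum of two distinct characters whose ratio has finite order.

In both cases $\tau$ has finite projective image. This is clear in the second case. In the first, inertia has finite image, so a power of Frobenius is central in the image of $\tau$. That power is scalar by Schur's lemma.

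By (M3), the restriction of $\rho_{f,\lambda}$ to the Weil group has Frobenius-semisimplification $\tau$, up to dual and twist. The unipotent part of Frobenius commutes with this semisimplification. The commutant of $\tau$ is $\mathbb C$ or $\mathbb C\times\mathbb C$, so the unipotent part is trivial.

Since the Weil group is dense in $G_{\mathbb Q_p}$, the projective image of $G_{\mathbb Q_p}$ under $\rho_{f,\lambda}$ is finite, of order independent of $\lambda$. The field $\mathbb Q_p$ has only finitely many extensions of a given degree. So the kernels of these projective representations intersect in an open subgroup. ∎

*Proof of Theorem A.* Choose $w_p$ above the place at which $F/K$ is ADZ. Let $F'$ be the compositum of $F$ and all the fields $\mathbb Q(\rho_{f_i,\lambda})$ with $\lambda\nmid p$.

By Lemma 6, an open subgroup of $D_p$ is central in $\mathrm{Gal}(F/K)$ and acts by scalars in all these representations. Hence $F'/K$ is ADZ at $w_p$.

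Apply Theorem E to $F'$, with $S=\{p\}$ and $\rho_p=\bigoplus_i\rho_{f_i,p}|_{G_K}$. Condition (i) holds by Lemma 5. This proves the main assertion.

In cases 1 and 2, the prime $p$ is admissible by definition. For case 3, write $\mathfrak a(\cdot)$ for the conductor exponent, so that $\mathfrak a(\pi_{f,p})=\operatorname{ord}_pN$.

A twist of the Steinberg representation has exponent $1$ or an even exponent, so it is excluded. If $\pi(\eta_1,\eta_2)$ has odd exponent $\mathfrak a(\eta_1)+\mathfrak a(\eta_2)$, then $\mathfrak a(\eta_1)\ne\mathfrak a(\eta_2)$. This would give
$$\operatorname{ord}_p(\operatorname{cond}\chi)=\mathfrak a(\eta_1\eta_2)=\max_i\mathfrak a(\eta_i)>\tfrac12\operatorname{ord}_pN,$$
which is also excluded. Hence $\pi_{f,p}$ is supercuspidal. ∎

## 6. Abelian varieties

*Proof of Theorem C.* Let $v\mid p$ be the given place, and let $\rho_p$ be the representation on $V=V_pA$. Enlarging $K$, we may assume that:

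* $A$ has good reduction $\overline A$ at $v$, over a field with $p^s$ elements;
* the Frobenius endomorphism $\pi$ of $\overline A$ lifts to $\widetilde\pi\in\operatorname{End}_K(A)\otimes\mathbb Q$;
* $\rho_p(G_K)$ is uniform.

For supersingular reduction a power of Frobenius is multiplication by an integer, so the lifting hypothesis does hold in that case.

For $\ell\ne p$, the module $V_\ell A$ is unramified at $v$. Frobenius acts on it as $\widetilde\pi$, which commutes with $G_K$. So the field $F$ generated over $K$ by the prime-to-$p$ torsion of $A$ is ADZ at $v$.

The representation $V$ is semisimple by Faltings [Fa1]. It remains to check condition (i) of Theorem E for $S=\{p\}$.

Let $\mathcal E\subset\operatorname{End}(V)$ be the commutant of $\widetilde\pi$. It is a subrepresentation containing $\mathfrak g_p$. By [Fo], $V$ is crystalline at $v$, and $D_{\rm cris}(V)$ is functorially the dual of $H^1_{\rm cris}(\overline A)[1/p]$. On the latter space, the $s$-th power of the crystalline Frobenius $\varphi$ is induced by $\pi$.

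Now $D_{\rm cris}(\mathcal E)$ is the commutant of $\pi$ in $\operatorname{End}(D_{\rm cris}(V))$. The operator $\varphi^s$ acts on it by conjugation by $\pi^{\pm1}$, hence trivially.

Consider the semisimple Lie algebra
$$\mathfrak s=\mathfrak g_p/(\mathfrak z_p+\mathfrak j_p).$$
Since $\rho_p(G_K)$ is uniform, the ideals of $\mathfrak g_p$ are $G_K$-stable. So $\mathfrak s$ is a subquotient of the representation $\mathcal E$. It is therefore crystalline, with $\varphi^s=1$ on $D_{\rm cris}(\mathfrak s)$.

The Lie algebra of inertia lies in $\mathfrak j_p$, so it acts trivially on $\mathfrak s$. Hence $\mathfrak s$ becomes unramified over a finite extension of $K_v$. For an unramified representation, the linearized crystalline Frobenius is the geometric Frobenius, after extension of scalars. So an open subgroup of $D_p$ acts trivially on $\mathfrak s$.

Thus $\operatorname{Lie}\rho_p(D_p)$ maps into the center of $\mathfrak s$, which is zero. This is condition (i), and Theorem E shows that $K^{\rm ab}(A_{\rm tors})$ has (B). ∎

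## References

[AD] F. Amoroso, R. Dvornicich, *A lower bound for the height in abelian extensions*, J. Number Theory 80 (2000).

[ADZ] F. Amoroso, S. David, U. Zannier, *On fields with Property (B)*, Proc. Amer. Math. Soc. 142 (2014).

[AT] F. Amoroso, L. Terracini, *Bogomolov property and Galois representations*, arXiv:2403.03319.

[AZ] F. Amoroso, U. Zannier, *A relative Dobrowolski lower bound over abelian extensions*, Ann. Scuola Norm. Sup. Pisa (4) 29 (2000).

[Car] H. Carayol, *Sur les représentations ℓ-adiques associées aux formes modulaires de Hilbert*, Ann. Sci. École Norm. Sup. (4) 19 (1986).

[CPT] A. Conti, P. Piras, L. Terracini, *The Bogomolov property for p-supercuspidal eigenforms*, arXiv:2605.31403.

[CT] A. Conti, L. Terracini, *Bogomolov property for Galois representations with big local image*, arXiv:2503.14052.

[DDMS] J. Dixon, M. du Sautoy, A. Mann, D. Segal, *Analytic pro-p groups*, 2nd ed., Cambridge University Press, 1999.

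[Fa1] G. Faltings, *Endlichkeitssätze für abelsche Varietäten über Zahlkörpern*, Invent. Math. 73 (1983).

[Fa2] G. Faltings, *Hodge–Tate structures and modular forms*, Math. Ann. 278 (1987).

[Fo] J.-M. Fontaine, *Sur certains types de représentations p-adiques du groupe de Galois d'un corps local; construction d'un anneau de Barsotti–Tate*, Ann. of Math. 115 (1982).

[Hab] P. Habegger, *Small height and infinite nonabelian extensions*, Duke Math. J. 162 (2013).

[Pir] P. Piras, *Bogomolov property for modular Galois representations with nontrivial nebentypus*, arXiv:2603.13523.

[Ple] A. Plessis, *Bogomolov property of some infinite nonabelian extensions of a totally v-adic field*, arXiv:2103.07270.

[Rib] K. Ribet, *Galois representations attached to eigenforms with Nebentypus*, Lecture Notes in Math. 601, Springer, 1977.

[Sah] S. Sahu, *Supersingular primes and Bogomolov property*, arXiv:2504.13498.

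[Sen] S. Sen, *Ramification in p-adic Lie extensions*, Invent. Math. 17 (1972).

[Ser] J.-P. Serre, *Local Fields*, Springer, 1979.

[Ter] L. Terracini, *The Bogomolov Property through Galois Representations*, arXiv:2606.27203.
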